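\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{reminder}[1]{\bigskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newcommand{\E}{\operatorname*{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cS}{\mathcal{S}}

\title{A Deterministic Massively Parallel 2-Approximation\\ for Minimum Weight Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
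We give a deterministic massively parallel algorithm that finds a vertex cover of at most twice the minimum weight in $O(\log\log d)$ rounds, on graphs with $n$ vertices and average degree $d$. It uses $O(n)$ words per machine and linear total memory. The previous algorithm with this round complexity, by Ghaffari, Jin and Nilis [SPAA'20], is randomized, has ratio $2+\eps$, and uses $\widetilde O(n)$ words per machine.

On unit weights our algorithm outputs a maximal matching. This improves exponentially on the deterministic $O(\log\Delta)$-round congested clique algorithm of Czumaj, Davies and Parter [SPAA'20], where $\Delta$ is the maximum degree. With $n^{1+\gamma}$ additional total memory for any constant $\gamma>0$, and hence in the congested clique, the number of rounds drops to $O(\log(2+\log d/\sqrt{\log n}))$. This is constant for $d\le 2^{O(\sqrt{\log n})}$.
\end{abstract}

\section{Introduction}

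Sequentially, a $2$-approximation of minimum weight vertex cover takes one deterministic pass over the edges: at each edge, subtract the smaller of the two remaining endpoint weights from both, and finally return the vertices whose weight has reached zero~\cite{BYE81}. In the Massively Parallel Computation (MPC) model with near-linear memory per machine, the \emph{round compression} technique of Czumaj et al.~\cite{CLM18} has led to $O(\log\log n)$-round algorithms for this problem and its relatives. These algorithms give up two features of the sequential one. They are randomized, even on unweighted graphs, and on weighted graphs their ratio is $2+\eps$, with a round complexity that grows as $\eps$ shrinks. We show that neither loss is necessary.

\subsection{Model Description}

In the MPC model~\cite{KSV10,GSZ11}, an $n$-vertex graph $G=(V,E)$ is spread arbitrarily over machines that have $S$ words of memory each. In a round, every machine computes locally and then sends and receives at most $S$ words. The \emph{total memory} is $S$ times the number of machines. We take $S=O(n)$, and all our local computations run in polynomial time within this space.

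A word has $\Omega(\log n)$ bits, and each vertex weight is a positive integer that fits in a word. Neither the number of rounds nor the number of words will depend on how large the weights are.\footnote{Arbitrary real weights can be brought to $O(\log(n/\eps))$ bits at the cost of a factor $1+\eps$, for $\eps\le1$. With $W=\max_{uv\in E}\min\{w(u),w(v)\}$, the optimum lies in $[W,nW]$. Truncate the weights at $5nW$ and round them up to multiples of $\eps W/n$; a $2$-approximation then uses no truncated vertex.}

\subsection{State-of-the-Art}

For unweighted graphs, the work of Czumaj et al.~\cite{CLM18} was followed by randomized $O(\log\log n)$-round algorithms for vertex cover with ratio $O(1)$~\cite{ABB19} and $2+\eps$~\cite{GGK18}. Behnezhad, Hajiaghayi and Harris~\cite{BHH19} then computed a maximal matching, and thus a $2$-approximate cover, in $O(\log\log\Delta)$ randomized rounds. In the congested clique, Censor-Hillel, Even, Flin and Halld\'orsson~\cite{CEFH25} refined this to $O(\log(2+\log d/\sqrt{\log n}))$ randomized rounds.

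For weighted graphs, Ghaffari, Jin and Nilis~\cite{GJN20} obtained a $(2+\eps)$-approximation with high probability in $O(\log\log d)$ rounds, for constant $\eps$ and with $\widetilde O(n)$ memory per machine. This is the work closest to ours. Ghaffari, Grunau and Mitrovi\'c~\cite{GGM22} reached the same randomized round complexity for $(1+\eps)$-approximate $b$-matching. The ratio $2$ is attained in $O(\log n)$ rounds by simulating the algorithm of Koufogiannakis and Young~\cite{KY09}. One can also reduce to maximal matching by replacing each vertex $v$ with $w(v)$ copies~\cite{GKP08}, but applying~\cite{BHH19} to the resulting graph takes memory that grows with the total weight.

\medskip
\noindent\textbf{A remark regarding deterministic algorithms.}
The deterministic bounds we are aware of are all logarithmic on general graphs. Czumaj, Davies and Parter~\cite{CDP20} find a maximal matching in $O(\log\Delta)$ rounds of the congested clique, and in $O(\log\Delta+\log\log n)$ rounds of MPC with strongly sublinear memory. Fischer, Giliberti and Grunau~\cite{FGG23} replace $\Delta$ by the arboricity in the latter bound.

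\subsection{Our Contributions}

A \emph{$w$-matching} puts nonnegative integers on the edges so that the sum at each vertex $v$ is at most $w(v)$. It is \emph{maximal} if every edge has an endpoint at which equality holds. For unit weights this is a maximal matching. Our main result is the following.

\begin{theorem}\label{thm:main}
On graphs with $n$ vertices and average degree $d$, a maximal $w$-matching, and with it a $2$-approximate minimum weight vertex cover, can be computed deterministically in $O(\log\log d)$ MPC rounds, with $O(n)$ memory per machine and $O(|E|+n)$ total memory.
\end{theorem}

With polynomial-time machines, no smaller constant ratio is possible unless the Unique Games Conjecture fails or $\mathrm P=\mathrm{NP}$~\cite{KR08}. A recent preprint~\cite{Ope26} states this hardness without the conjecture. The number of rounds, on the other hand, can be reduced if slightly more total memory is available.

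\begin{theorem}\label{thm:fast}
For every constant $\gamma\in(0,1]$, the same output can be computed deterministically in $O\big(\log(2+\log d/\sqrt{\log n})\big)$ MPC rounds, with $O(n)$ memory per machine and $O(|E|+n^{1+\gamma})$ total memory.
\end{theorem}

For $d=n^{\Omega(1)}$ both bounds are $O(\log\log n)$. We do not settle whether a constant number of rounds suffices on all graphs. To our knowledge this is open even for randomized algorithms and unit weights.

Our method keeps the vertex partitioning of~\cite{CLM18}, but the machines do not simulate a local algorithm. Each of them solves a linear program on its part. The analysis only compares objective values, so it has no errors to follow from one iteration to the next. It needs so little independence that all relevant partitions can be tried in parallel.

\medskip
\noindent\textbf{Implications for Congested Clique.}
An MPC algorithm on $O(n)$ machines with $O(n)$ words of $O(\log n)$ bits each runs in the congested clique with constant overhead, by deterministic routing~\cite{Len13,BDH18}. So Theorem~\ref{thm:fast} holds there for polynomially bounded weights. This makes the maximal matching bound of~\cite{CEFH25} deterministic and extends it to weights.

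\medskip
\noindent\textbf{Roadmap.}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:algo} describes the algorithm behind Theorem~\ref{thm:main}, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:sparse} proves Theorem~\ref{thm:fast}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simple, logarithms are binary, and $\log\log d$ stands for $\log\log\max\{d,4\}$. We assume that $n$ exceeds a large constant, since otherwise the input fits on one machine. We write $[k]=\{1,\dots,k\}$ and $f(U)=\sum_{u\in U}f(u)$.

A \emph{fractional $w$-matching} is a vector $x\in\mathbb R_{\ge0}^E$ whose \emph{loads} $y_v(x)=\sum_{e\ni v}x_e$ satisfy $y_v(x)\le w(v)$. The \emph{slack} of $v$ is $\sigma_v(x)=1-y_v(x)/w(v)$, and $v$ is \emph{saturated} if its slack is zero. To \emph{commit} an (integral) $w$-matching means to add it to the output, subtract its loads from the weights, and delete the vertices of weight zero. What is left is the \emph{residual graph}.

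Sorting and prefix sums take $O(1)$ deterministic rounds with linear total memory~\cite{Goo99,GSZ11}. We use them without comment to sum values by key, to place all edges of a vertex on one machine, and to give every machine a copy of a table of $O(n)$ words. We call a number \emph{short} if it is a binary fixed-point number of $O(1)$ words.

\begin{lemma}[Flows]\label{lem:flow}
One machine can do the following on a graph with $O(n)$ edges.
\begin{enumerate}
\item[(a)] Given short vertex bounds, edge capacities and edge profits, find a vector $x\ge0$ of maximum profit that respects the bounds and capacities and has short entries.
\item[(b)] Let the graph be bipartite, and let $T_0,T_1$ be subsets of its two sides. Suppose that each $T_j$ is saturated by some fractional $w$-matching. Find an integral $w$-matching that saturates $T_0\cup T_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), replace each vertex $v$ by $v',v''$ and each edge $uv$ by $u'v'',u''v'$. Solutions lift to this bipartite graph by copying and project back by averaging, so it suffices to solve the bipartite problem. After scaling, that is a minimum cost flow problem with integer data. Capacity scaling finds an integral optimum in polynomial time and linear space~\cite{AMO93}.

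For (b), integrality of flows shows that each $T_j$ is saturated by an integral $w$-matching. The Mendelsohn--Dulmage theorem~\cite{MD58} says that if subsets of the two sides of a bipartite graph are each covered by a matching, then one matching covers both. Apply it to the graph with $w(v)$ copies of each $v$, in which copies of adjacent vertices are adjacent. So the required $w$-matching exists, and a feasible flow computation on the original graph finds one.
\end{proof}

\begin{lemma}[Hash families]\label{lem:hash}
Let $Q\le n^{O(1)}$.
\begin{enumerate}
\item[(a)] If $Q$ is a prime power, there is an explicit family of $n^{O(1)}$ maps $V\to[Q]$ whose values are uniform and $3$-wise independent.
\item[(b)] If $Q$ is a power of two and $0<\eta<1$, there is an explicit family of $(Q\log n/\eta)^{O(1)}$ maps $V\to[Q]$ under which any two distinct vertices take any two given values with probability $(1\pm\eta)/Q^2$.
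\end{enumerate}
\end{lemma}
Part (a) comes from quadratic polynomials over an extension field of $\F_Q$. Part (b) is from~\cite{NN93,AGHP92}. We also use the method of conditional expectations, in the form introduced for the congested clique in~\cite{CPS17}.

\begin{lemma}[Conditional expectations]\label{lem:condexp}
Let $\Omega=[n^{O(1)}]$, and let $\Psi:\Omega\to\mathbb Z$ be a sum of functions with short values, each of which can be evaluated by one machine. In $O(1)$ rounds we can find $\omega\in\Omega$ with $\Psi(\omega)\le\E\Psi$.
\end{lemma}
\begin{proof}
Cut the current range into at most $n$ nearly equal intervals. Each machine sums its function over each interval. Add these sums across machines, keep an interval of least average, and repeat $O(1)$ times.
\end{proof}

\section{The Algorithm}\label{sec:algo}

The algorithm works in phases. Each phase commits a $w$-matching whose saturated vertices cover most of the residual edges. We first describe a linear program that identifies such vertices, then explain how it is distributed, and finally give the full algorithm.

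\subsection{Centralized Algorithm}\label{sec:central}

Fix a power of two $k\ge8$ and positive integer \emph{volumes} $\delta(v)\ge\deg(v)$, and put $M=\delta(V)$. Let $\rho(v)$ be the power of two, possibly with negative exponent, that satisfies
\[
\frac{w(v)}{2\delta(v)}<\rho(v)\le\frac{w(v)}{\delta(v)}.
\]
Give each edge $uv$ the \emph{capacity} $c_{uv}=k^2\min\{\rho(u),\rho(v)\}$. This scale is modeled on the initial edge values in~\cite{GJN20}. Our program is
\[
\LP(G):\qquad\text{maximize}\quad\val(x)=\sum_{e\in E}\frac{x_e}{c_e}\quad\text{over fractional $w$-matchings with }x\le c.
\]
Throughout, $x^*$ denotes an optimal solution. A centralized phase would simply compute $x^*$. The next two statements show that its saturated vertices cover all but $4M/k^2$ edges, and that any solution of nearly optimal value does almost as well.

\begin{observation}\label{obs:half}
A fractional $w$-matching has at most $4M/k^2$ edges with $x_e>c_e/2$.
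\end{observation}
\begin{proof}
Charge such an edge to an endpoint $v$ with the smaller value of $\rho$. Then $x_e>k^2w(v)/(4\delta(v))$, so $v$ is charged at most $4\delta(v)/k^2$ times.
\end{proof}

\begin{lemma}\label{lem:maximal}
Every feasible solution $x$ of $\LP(G)$ satisfies
\[
\sum_{uv\in E}\min\{\sigma_u(x),\sigma_v(x)\}\le\frac{4M}{k^2}+k^2\big(\val(x^*)-\val(x)\big).
\]
\end{lemma}
\begin{proof}
The edges with $x_e>c_e/2$ contribute at most $4M/k^2$. Increase every other edge $e=uv$ by $c_e\min\{\sigma_u(x),\sigma_v(x)\}/k^2$. This respects the capacities, and the load of $v$ grows by at most $\deg(v)\rho(v)\sigma_v(x)\le\sigma_v(x)w(v)$. The new vector is therefore feasible, so its gain in value is at most $\val(x^*)-\val(x)$.
\end{proof}

\subsection{Overview}

\noindent\textbf{A recap on the approach of Ghaffari, Jin and Nilis~\cite{GJN20}.}
Following~\cite{GGK18}, they split the vertices randomly into $\sqrt d$ parts and run $\Theta(\log d)$ steps of a primal-dual process in each part. Random thresholds and Chernoff bounds keep this process close to the one on the whole graph. A vertex enters the cover once its slack is $O(\eps)$, which is the source of the ratio $2+\eps$.

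\medskip
\noindent\textbf{Averaging optimal solutions.}
We split the vertices into $q\approx\sqrt d$ parts, multiply the capacities by $q$, and solve the program inside each part. For a typical partition, the restriction of $qx^*$ to the parts is almost feasible, so the parts together achieve almost the value of $x^*$. The average of their solutions over many partitions is feasible for $\LP(G)$, and Lemma~\ref{lem:maximal} applies to it. Since slack is affine and nonnegative, a vertex with small slack in the average has small slack for most partitions. Averages of optimal solutions over random subgraphs are a familiar tool in stochastic matching; see, e.g.,~\cite{BDH20}.

\medskip
\noindent\textbf{Trying all partitions.}
We cannot search directly for a partition that suits $x^*$, because $x^*$ is unknown. Instead we build $rq$ partitions that suit every fixed vector on average, while keeping each edge at most $r$ times. The construction is a form of two-point sampling~\cite{CG89}. It costs a factor $r$ in total memory. We therefore start with constant $r$ and let it grow as the graph shrinks, much as Andoni et al.~\cite{ASS18} reuse freed memory for connectivity.

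\medskip
\noindent\textbf{Saturating vertices exactly.}
To turn small slack into zero slack, a machine cuts its part into two sides and sets aside a few vertices of one side. This frees a little weight at almost every vertex of the other side. The remaining nearly saturated vertices of the first side can then scale up their edges until they are saturated. Lemma~\ref{lem:flow}(b) combines the solutions for the two sides and makes them integral.

\subsection{MPC Simulation}\label{sec:mpc}

A \emph{phase with parameter $k$}, where $k\ge8$ is a power of two, applies to a graph $G=(V,E)$ with at most $n$ vertices and $m\ge k^{24}n$ edges. Set
\[
D=\lceil m/n\rceil,\qquad \delta(v)=\deg(v)+D,\qquad r=k^{12},
\]
and let $q$ be a prime in $[\sqrt D,2\sqrt D]$. Note that $M\le4m$, that $D\le\delta(v)\le2n$, and that $r\le q$. The capacities are those of Section~\ref{sec:central}.

The set of \emph{seeds} is $\cS=\{0,\dots,r-1\}\times\F_q$, and $\E_s$ denotes the average over $\cS$. Given a map $\beta=(\beta_1,\beta_2,\beta_3):V\to\F_q^3$, the seed $s=(i,\alpha)$ partitions $V$ into $q$ \emph{classes} according to the value of
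\[
h_s(v)=\beta_1(v)+i\beta_2(v)+\alpha\beta_3(v).
\]
An edge $uv$ is \emph{degenerate} if $\beta_3(u)=\beta_3(v)$. Otherwise its \emph{slope} is
\[
p(uv)=\left(\frac{\beta_1(u)-\beta_1(v)}{\beta_3(u)-\beta_3(v)},\ \frac{\beta_2(u)-\beta_2(v)}{\beta_3(u)-\beta_3(v)}\right)\in\F_q^2,
\]
and $h_s(u)=h_s(v)$ holds exactly when $p(uv)$ lies on the line $\ell_s=\{p:p_1+ip_2+\alpha=0\}$. Let $E'_s$ consist of the nondegenerate edges with slope on $\ell_s$, and let $\deg'_s$ denote degrees in $E'_s$. Each edge lies in at most $r$ of these sets, one for each $i$.

A class is \emph{heavy} if its volume exceeds $2M/q$. A vertex $v$ is \emph{crowded} for $s$ if its class is heavy or $q\deg'_s(v)>2\delta(v)$. Let $E_s$ consist of the edges of $E'_s$ with no crowded endpoint, and let $\deg_s$ denote degrees in $E_s$. Thus
\begin{equation}\label{eq:deg}
q\deg_s(v)\le2\delta(v)\qquad\text{for all }v\in V.
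\end{equation}
The subgraphs of $(V,E_s)$ induced by the classes are the \emph{pieces} of $s$. The program for the seed $s$ is
\[
\LP_s:\qquad\text{maximize }\val(x)\text{ over fractional $w$-matchings supported on $E_s$ with }x\le qc.
\]
It splits into independent programs, one for each piece.

It remains to choose $\beta$. Let $N_v(p)$ count the edges at $v$ with slope $p$, let $X_v=\sum_pN_v(p)^2$, and let $W_s$ be the total volume of the heavy classes of $s$. We use the potential
\[
\Psi(\beta)=q\cdot\#\{\text{degenerate edges}\}+\sum_{v\in V}\left\lceil\frac{q^2X_v}{\delta(v)}\right\rceil+\Big\lceil q\E_sW_s\Big\rceil,
\]
where $\beta$ ranges over the family of Lemma~\ref{lem:hash}(a) with $Q=q^3$. Algorithm~\ref{alg:main} gives the whole procedure. The constant $K$ in it is fixed in Section~\ref{sec:rounds}.

\begin{algorithm}[ht]
\begin{enumerate}
\item Input: a graph with $m_0$ edges and weights $w$.
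\item While the residual graph has $m\ge K^{24}n$ edges, let $\mu=\min\{m_0/m,\ m/(K^{24}n)\}$, let $k$ be the largest power of two with $k\le K\mu^{1/24}$, and run a phase with parameter $k$:
\begin{enumerate}
\item Find $\beta$ with $\Psi(\beta)\le\E\Psi$. Send each piece of each seed to its own machine.\label{ln:beta}
\item For every $s\in\cS$, compute an optimal solution $x^s$ of $\LP_s$.\label{ln:solve}
\item Compute $\bar\sigma_v=\E_s\sigma_v(x^s)$ for all $v$. Assign each residual edge to an endpoint with the smaller $\bar\sigma$, and let $g(v)$ be the number of edges assigned to $v$.\label{ln:assign}
\item Choose a seed $s$ that maximizes $g(F_s)$, where $F_s=\{v:\sigma_v(x^s)\le1/k\}$.\label{ln:choose}
\item Round $x^s$ in each piece of $s$ by Lemma~\ref{lem:round}, and commit the result.\label{ln:round}
\end{enumerate}
\item Gather the residual graph on one machine and commit a greedy maximal $w$-matching.\label{ln:final}
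\item Return the sum of the committed $w$-matchings and the vertices that it saturates.
\end{enumerate}
\caption{Deterministic MPC algorithm for minimum weight vertex cover}\label{alg:main}
\end{algorithm}

\section{Analysis}\label{sec:analysis}

We check in Section~\ref{sec:memory} that a phase can be implemented, bound the number of phases in Section~\ref{sec:rounds}, and derive the ratio in Section~\ref{sec:ratio}. In statements about a single phase, all hidden constants are absolute.

\subsection{Memory Constraint}\label{sec:memory}

\begin{lemma}\label{lem:memory}
A phase with parameter $k$ takes $O(1)$ rounds, with $O(n)$ memory per machine and $O(k^{12}m)$ total memory.
\end{lemma}
\begin{proof}
The first two terms of $\Psi$ are sums of quantities that each depend on the edges at one vertex. The third depends only on the table of volumes. So Lemma~\ref{lem:condexp} finds $\beta$.

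There are at most $rm$ pairs $(s,e)$ with $e\in E'_s$, and at most $rqn=O(rm)$ pairs $(s,v)$. Sorting and summing these records identifies the crowded vertices and groups the edges into pieces. The piece of a heavy class has no edges. By~\eqref{eq:deg}, any other piece has at most
\[
\frac12\cdot\frac2q\cdot\frac{2M}{q}\le\frac{8m}{D}\le8n
\]
edges. There are $rq^2=O(rm/n)$ pieces, so we can afford one machine for each.

Line~\ref{ln:solve} is local by Lemma~\ref{lem:flow}(a); the profits $1/c_e$ are short because they are powers of two. Lines~\ref{ln:assign} and~\ref{ln:choose} sum and compare short numbers over the same records, since $\bar\sigma_v=1-\sum_sy_v(x^s)/(rq\,w(v))$. Line~\ref{ln:round} is local by Lemma~\ref{lem:round}.
\end{proof}

\subsection{Round Complexity}\label{sec:rounds}

The key lemma measures the progress of one phase.

\begin{lemma}\label{lem:phase}
There is an absolute constant $C$ such that a phase with parameter $k$ leaves at most $Cm/k$ residual edges.
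\end{lemma}

We first use it to count the phases. Let $K$ be a power of two with $K\ge\max\{8,4C\}$.

\begin{theorem}\label{thm:rounds}
Algorithm~\ref{alg:main} takes $O(\log\log d)$ rounds, with $O(n)$ memory per machine and $O(m_0+n)$ total memory.
\end{theorem}
\begin{proof}
Inside the loop we have $\mu\ge1$. Hence $k\ge K\ge8$ and $k^{24}\le K^{24}\mu\le m/n$, so the phase is applicable. Also $k^{12}m\le K^{12}\sqrt{m_0m}=O(m_0)$, so Lemma~\ref{lem:memory} gives the memory bounds. Line~\ref{ln:final} handles $O(n)$ edges.

Since $k>K\mu^{1/24}/2$, a phase leaves at most $m/(2\mu^{1/24})$ edges. Put $a=\log(m_0/m)$ and $b=\log(m/(K^{24}n))$. While the loop runs, $a,b\ge0$ and $a+b\le\log d$. Each phase increases $a$, and decreases $b$, by at least $1+\min\{a,b\}/24$. As long as $a\le b$, the new value of $a$ is at least $1+25a/24$. Afterwards the new value of $b$ is at most $23b/24-1$. Each of these two stages lasts $O(\log\log d)$ phases.
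\end{proof}

We now prove Lemma~\ref{lem:phase}. The first step is to show that the sets $E_s$ sample the edges at most vertices accurately. For a function $\phi$ on the pairs $(v,e)$ with $v\in e$, define
\[
\err_s(v,\phi)=\Big|\,q\sum_{e\in E_s,\ e\ni v}\phi(v,e)-\sum_{e\in E,\ e\ni v}\phi(v,e)\Big|.
\]
Define $\err'_s(v,\phi)$ in the same way with $E'_s$ in place of $E_s$.

\begin{lemma}\label{lem:potential}
The map chosen in Line~\ref{ln:beta} satisfies $\Psi(\beta)=O(m)$.
\end{lemma}
\begin{proof}
We bound the expectations of the three terms for a random $\beta$. An edge is degenerate with probability $1/q$, so the first term has expectation $m$.

Given $\beta(v)$, an edge at $v$ has any particular slope with probability $(q-1)/q^3\le q^{-2}$, and two different edges at $v$ behave independently. Hence $\E X_v\le\deg(v)+\deg(v)^2/q^2$, and
\[
q^2\E X_v\le4D\deg(v)+\deg(v)^2\le2\delta(v)^2.
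\]
So the second term has expectation at most $2M+n$.

For a fixed seed, the values $h_s(v)$ are uniform and pairwise independent. The volume $A$ of a fixed class therefore has mean $M/q$ and variance at most $\sum_v\delta(v)^2/q\le2nM/q$. If $A>2M/q$, then $A\le2(A-M/q)\le(2q/M)(A-M/q)^2$. Thus each class contributes at most $4n$ to the expectation of $W_s$. The third term has expectation at most $4q^2n+1=O(m)$.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sampling}
Every $\phi$ with values in $[0,1]$ satisfies $\E_s\sum_v\err_s(v,\phi)=O(m/k^6)$.
\end{lemma}
\begin{proof}
Fix $v$. Let $\psi(p)$ be the sum of $\phi(v,e)$ over the edges at $v$ with slope $p$, and put $\Sigma=\psi(\F_q^2)$. Then $0\le\psi(p)\le N_v(p)$. Consider all $q^2$ lines $\ell_{(i,\alpha)}$ with $i,\alpha\in\F_q$. Every point is on exactly $q$ of them, and two distinct points share at most one. Therefore $\sum_\ell\psi(\ell)=q\Sigma$ and $\sum_\ell\psi(\ell)^2\le qX_v+\Sigma^2$, which gives
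\[
\sum_\ell\big(q\psi(\ell)-\Sigma\big)^2=q^2\Big(\sum_\ell\psi(\ell)^2-\Sigma^2\Big)\le q^3X_v.
\]
Keeping only the $rq$ terms that belong to seeds, we get $\E_s(q\psi(\ell_s)-\Sigma)^2\le q^2X_v/r$.

Now $\err'_s(v,\phi)$ is at most $|q\psi(\ell_s)-\Sigma|$ plus the number of degenerate edges at $v$. By Cauchy--Schwarz, Lemma~\ref{lem:potential} and $r\le q$,
\begin{equation}\label{eq:errprime}
\E_s\sum_v\err'_s(v,\phi)\le\sum_v\sqrt{\frac{q^2X_v}{r}}+\frac{2\Psi(\beta)}q\le\sqrt{\frac{M\Psi(\beta)}r}+\frac{2\Psi(\beta)}q=O\Big(\frac m{\sqrt r}\Big).
\end{equation}

Passing from $E'_s$ to $E_s$ increases the total error by at most $2q|E'_s\setminus E_s|$, which is at most twice the sum of $q\deg'_s(v)$ over the crowded vertices. If $q\deg'_s(v)>2\delta(v)$, then
\[
q\deg'_s(v)\le2\big(q\deg'_s(v)-\deg(v)\big)=2\err'_s(v,1).
\]
Every other crowded vertex lies in a heavy class and has $q\deg'_s(v)\le2\delta(v)$. So the increase is at most $4\sum_v\err'_s(v,1)+4W_s$. Its average is $O(m/\sqrt r)$, by~\eqref{eq:errprime} for the constant function $1$ and by $\E_sW_s\le\Psi(\beta)/q$. Finally, $\sqrt r=k^6$.
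\end{proof}

Next we show that the average of the computed solutions is nearly optimal.

\begin{lemma}\label{lem:value}
The vector $\bar x=\E_sx^s$ is feasible for $\LP(G)$, and $\val(\bar x)\ge\val(x^*)-O(m/k^4)$.
\end{lemma}
\begin{proof}
An average of fractional $w$-matchings is a fractional $w$-matching. An edge $e$ is used by at most $r$ of the $rq$ seeds, each time with value at most $qc_e$. Hence $\bar x_e\le c_e$.

For the value, we construct a feasible solution of each $\LP_s$ from $x^*$. The functions
\[
\phi_1(v,e)=\frac{\delta(v)\,x^*_e}{k^2w(v)},\qquad\phi_2(v,e)=\frac{x^*_e}{c_e}
\]
take values in $[0,1]$. Fix $s$ and put $\theta_v=k^2\err_s(v,\phi_1)/\delta(v)$. The restriction of $qx^*$ to $E_s$ has load at most $(1+\theta_v)w(v)$ at $v$. So the vector with entries $qx^*_{uv}/(1+\theta_u+\theta_v)$ on $E_s$ is feasible for $\LP_s$. We have $z/(1+\theta)\ge z-\theta$ for $z\in[0,1]$ and $\theta\ge0$. Together with~\eqref{eq:deg}, this gives
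\begin{align*}
\val(x^s)&\ge q\sum_{e\in E_s}\frac{x^*_e}{c_e}-\sum_vq\deg_s(v)\,\theta_v\\
&\ge\val(x^*)-\frac12\sum_v\err_s(v,\phi_2)-2k^2\sum_v\err_s(v,\phi_1).
\end{align*}
Average over $s$ and apply Lemma~\ref{lem:sampling}.
\end{proof}

The last ingredient is the rounding step.

\begin{lemma}[Rounding]\label{lem:round}
Let $k$ be a power of two with $8\le k\le n$. On a graph with $O(n)$ edges, let $x$ be a fractional $w$-matching with short entries $x_{uv}\le k^{-4}\min\{w(u),w(v)\}$. Let $F=\{v:\sigma_v(x)\le1/k\}$, and let $g\ge0$ be a function on the vertices with short values. One machine can find an integral $w$-matching that saturates a set $T\subseteq F$ with $g(T)\ge(1-7/k)\,g(F)$.
\end{lemma}
\begin{proof}
Put $\eps=1/k$. Give the vertices uniform, $3$-wise independent labels from $\{0,1\}\times[k]$. The first coordinate is the \emph{side} of the vertex. The vertex is \emph{spare} if the second coordinate is at most $4$. Summing over the neighbors $u$ of $v$ on the opposite side, define
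\[
Y_v=2\sum_ux_{uv},\qquad Z_v=2\sum_{u\text{ not spare}}x_{uv}.
\]
Given the label of $v$, these are sums of pairwise independent terms. Their means are $y_v(x)$ and $(1-4\eps)y_v(x)$, and their variances are at most $\sum_{e\ni v}x_e^2\le\eps^4w(v)^2$.

Call $v$ \emph{overloaded} if $Z_v>(1-3\eps)w(v)$. By Chebyshev's inequality this has probability at most $\eps^2$. Let $Y^*_v$ be the part of the sum $Y_v$ that comes from neighbors that are not overloaded, and set
\[
T=\{v\in F:\ v\text{ is not spare and }Y^*_v\ge(1-3\eps)w(v)\}.
\]
A vertex $v\in F$ can miss $T$ in only three ways. It is spare with probability $4\eps$. It has $Y_v<(1-2\eps)w(v)$ with probability at most $\eps^2$, by Chebyshev's inequality. It has $Y_v-Y^*_v>\eps w(v)$ with probability at most $2\eps$, by Markov's inequality, since
\[
\E[Y_v-Y^*_v]\le2\sum_{u:\,uv\in E}x_{uv}\Pr[u\text{ is overloaded}]\le2\eps^2w(v).
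\]
Hence $\E g(T)\ge(1-7\eps)g(F)$. The machine goes through the family of Lemma~\ref{lem:hash}(a) and fixes a labeling that attains this bound.

Keep only the edges between the two sides, and let $T_j$ be the part of $T$ on side $j$. For a fixed $j$, put the value $2x_{uv}w(v)/Y^*_v$ on each such edge with $v\in T_j$ and $u$ not overloaded, and put zero elsewhere. Every $v\in T_j$ gets load exactly $w(v)$. No vertex of $T_j$ is spare, so a vertex $u$ of the other side that is not overloaded gets load at most $Z_u/(1-3\eps)\le w(u)$. All other loads are zero. Thus each $T_j$ is saturated by a fractional $w$-matching, and Lemma~\ref{lem:flow}(b) applies.
\end{proof}

\begin{reminder}{Lemma~\ref{lem:phase}}
A phase with parameter $k$ leaves $O(m/k)$ residual edges.
\end{reminder}

\begin{proof}
Slack is affine in $x$, so $\bar\sigma_v=\sigma_v(\bar x)$. Lemmas~\ref{lem:maximal} and~\ref{lem:value} give
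\[
\sum_vg(v)\bar\sigma_v=\sum_{uv\in E}\min\{\bar\sigma_u,\bar\sigma_v\}=O(m/k^2).
\]
By Markov's inequality, $v\notin F_s$ for at most a $k\bar\sigma_v$ fraction of the seeds. Since $g(V)=m$, the seed chosen in Line~\ref{ln:choose} has $g(F_s)\ge m-O(m/k)$.

For every edge $e$ and either endpoint $v$,
\[
x^s_e\le qc_e\le2\sqrt D\cdot\frac{k^2w(v)}D\le2k^{-10}w(v)\le k^{-4}w(v).
\]
So Lemma~\ref{lem:round} applies in every piece. The pieces of $s$ are vertex-disjoint. Their roundings therefore form a $w$-matching, which saturates a set $T$ with $g(T)\ge(1-7/k)g(F_s)\ge m-O(m/k)$. Committing it deletes all $g(T)$ edges assigned to $T$.
\end{proof}

\subsection{Approximation Ratio}\label{sec:ratio}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:rounds} bounds the rounds and the memory. Each committed vector respects the residual weights, so their sum $x$ is a $w$-matching of the input. No edge survives Line~\ref{ln:final}. Hence $x$ is maximal, and its saturated vertices form a vertex cover $U$. For any vertex cover $U^*$, the duality argument of~\cite{BYE81} gives
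\[
w(U)=\sum_{v\in U}y_v(x)\le2\sum_{e\in E}x_e\le2\sum_{v\in U^*}y_v(x)\le2w(U^*).\qedhere
\]
\end{proof}

\section{Constant Rounds for Sparse Graphs}\label{sec:sparse}

Fix $\gamma\in(0,1]$ and let $\Lambda=2^{\lceil\sqrt{\log n}\rceil}$. Any fixed power of $\Lambda$ is at most $n^\gamma$ for large $n$. Theorem~\ref{thm:fast} follows once we can finish sparse residual graphs quickly.

\begin{proposition}\label{prop:sparse}
On a graph with at most $n\Lambda$ edges, a maximal $w$-matching can be computed deterministically in $O(1)$ rounds, with $O(n)$ memory per machine and $O(n^{1+\gamma})$ total memory.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
If $d>n^{\gamma/2}$, the claimed bound is $\Theta(\log\log n)$ and Theorem~\ref{thm:main} applies. Otherwise, while $m>n\Lambda$, run a phase with the largest power of two $k\le(m/n)^{1/24}$. This uses total memory $O(m\sqrt{m/n})=O(n^{1+\gamma})$. It reduces $m/n$ to at most $2C(m/n)^{23/24}\le(m/n)^{24/25}$. After $O(\log(2+\log d/\log\Lambda))$ phases we can apply Proposition~\ref{prop:sparse}.
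\end{proof}

To prove the proposition, discard isolated vertices. Let $H$ be the set of vertices of degree at least $\Lambda^{26}$, and let $L=V\setminus H$. These sets stay fixed, except that saturated vertices leave them. Note that $|H|\le2n/\Lambda^{25}\le n/\Lambda^{24}$. We treat the edges inside $H$, between $H$ and $L$, and inside $L$, in this order, leaving $O(n)$ residual edges of each kind. One machine then finishes greedily.

If there are more than $n$ edges inside $H$, run one phase on $G[H]$ with $k=\Lambda$ and with $|H|$ in the role of $n$. Each real machine simulates several of the smaller machines of this phase. By Lemmas~\ref{lem:memory} and~\ref{lem:phase}, this takes $O(n\Lambda^{13})$ total memory and leaves $O(n)$ edges inside $H$. The next two lemmas handle the other two kinds of edges and so complete the proof.

\begin{lemma}\label{lem:mixed}
Within the bounds of Proposition~\ref{prop:sparse}, we can commit a $w$-matching that leaves $O(n)$ edges between $H$ and $L$.
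\end{lemma}
\begin{proof}
Let $B$ be the residual bipartite graph between $H$ and $L$. Consider $\LP(B)$ with $k=\Lambda$, where $\delta(v)$ is the degree that $v$ had when $H$ was defined. Then $M\le2n\Lambda$.

\medskip\noindent\textbf{Solving the program.}
Partition $L$ into groups $L_1,\dots,L_\Lambda$ by a random map from Lemma~\ref{lem:hash}(b), with $Q=\Lambda$ and $\eta=\Lambda^{-27}$. For every $\phi:L\to\mathbb R_{\ge0}$ and every $j$,
\begin{equation}\label{eq:groups}
\E\big(\Lambda\phi(L_j)-\phi(L)\big)^2\le\Lambda\sum_{u\in L}\phi(u)^2+\Lambda^{-25}\phi(L)^2.
\end{equation}
Indeed, the first term bounds the left side when $\eta=0$. When the square is expanded, the term of a pair $u,u'$ has absolute value at most $\Lambda^2\phi(u)\phi(u')$, and the bias changes its expectation by at most $\eta$ times this amount.

For $\phi=\delta$, the right side of~\eqref{eq:groups} is at most $2n\Lambda^{28}+4n^2\Lambda^{-23}\le n^2$. So a given group has volume above $3n$ with probability at most $\Lambda^{-2}$, and some group does with probability at most $1/\Lambda$.

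For $v\in H$, take $\phi(u)=x^*_{uv}\le\Lambda^{-24}w(v)$, with $\phi(u)=0$ for non-neighbors. The right side of~\eqref{eq:groups} is then at most $\Lambda^{-22}w(v)^2$. Hence
\[
\theta_v=\frac1{w(v)}\sum_{j}\big|\Lambda\phi(L_j)-\phi(L)\big|
\]
has expectation at most $\Lambda^{-10}$. Divide the entries of $x^*$ at each $v\in H$ by $1+\theta_v$. Afterwards each group puts load at most $w(v)/\Lambda$ on $v$. The loss in value is at most $\sum_{v\in H}\delta(v)\theta_v$, which exceeds $n/\Lambda^3$ with probability at most $2\Lambda^{-6}$. So some partition has all group volumes at most $3n$ and loss at most $n/\Lambda^3$.

The family has $\Lambda^{O(1)}$ members. We try in parallel all those whose group volumes are at most $3n$. One machine per group solves the program on the edges of that group, with the bound $w(v)/\Lambda$ at each $v\in H$ and with the capacities unchanged. The union of the group solutions is feasible for $\LP(B)$. Keep a partition whose union $x$ has the largest value. Then $\val(x)\ge\val(x^*)-n/\Lambda^3$.

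\medskip\noindent\textbf{Choosing the vertices to saturate.}
Let $F=\{u\in L:\sigma_u(x)\le1/\Lambda\}$ and $T_L=F\setminus L_1$. Each $u\in L\setminus F$ \emph{offers} the amount $\rho(u)/\Lambda$ on each of its edges. These offers total at most $w(u)/\Lambda<w(u)-y_u(x)$. Let $T_H$ consist of the vertices $v\in H$ that are offered at least $w(v)-y_v(x)$ in total. If each of them accepts exactly that amount, $x$ grows to a fractional $w$-matching $x'$ that saturates $T_H$.

Consider the edges between $H\setminus T_H$ and $L\setminus F$. By Observation~\ref{obs:half}, at most $n$ of them have $x_e>c_e/2$. Starting from $x$, all the others can be increased simultaneously by $c_e/\Lambda^3$, since this is at most the offer on $e$ and at most $c_e/2$. Each gains $\Lambda^{-3}$ in value, so there are at most $n$ of these as well. At most $3n$ edges meet $L_1$. Hence $T_H\cup T_L$ covers all but $5n$ edges of $B$.

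\medskip\noindent\textbf{Saturating them.}
Within the edges of each group, make the supports of $x$ and of $x'$ acyclic. To do so, repeatedly take a cycle, which is even, and alternately raise and lower its entries until one vanishes. Capacities no longer matter. This preserves the load that each group puts on each vertex. Each of the two supports now has at most $|L|+\Lambda|H|\le2n$ edges, and we send their union to one machine.

On this union, $x'$ still saturates $T_H$. To saturate $T_L$, divide the entries of $x$ at each $u\in T_L$ by $1-\sigma_u(x)$ and set all other entries to zero. The group $L_1$ is not used, so the load of $v\in H$ is at most
\[
(\Lambda-1)\cdot\frac{w(v)}\Lambda\cdot\frac1{1-1/\Lambda}=w(v).
\]
Lemma~\ref{lem:flow}(b) now gives a $w$-matching that saturates $T_H\cup T_L$.
\end{proof}

For the edges inside $L$ we use a local procedure in the tradition of~\cite{II86,KY09}, and we derandomize many of its steps at once, as in~\cite{CDP20}. Neighborhoods are collected in constant time by an idea from~\cite{CZ22,BCC24} that is also used in~\cite{CEFH25}.

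\begin{lemma}\label{lem:low}
Within the bounds of Proposition~\ref{prop:sparse}, we can commit a $w$-matching that leaves at most $7n$ edges inside $L$.
\end{lemma}
\begin{proof}
We work in the residual graph on $L$. Let $m$ be its current number of edges. All its degrees are below $\Delta_0=\Lambda^{26}$.

\medskip\noindent\textbf{One local step.}
With the current weights and degrees, put $\pi(v)=w(v)/(\deg(v)+32)$. Assign each edge to its endpoint with the smaller $\pi$, breaking ties by identifier, and let $g(v)$ count the edges assigned to $v$. Call $v$ \emph{good} if $g(v)\ge(\deg(v)+32)/8$. At least $m-(2m+32n)/8\ge\frac34(m-6n)$ edges are assigned to good vertices.

Let $P=1024$, and draw labels $(a_v,b_v)\in[P]\times[\Delta_0]$ from Lemma~\ref{lem:hash}(b) with $\eta=1/3$. A good vertex $v$ with $a_v=1$ is a \emph{requester}. It deals $2w(v)$ unit requests cyclically over its $g(v)$ assigned edges, starting at position $b_v\bmod g(v)$. A vertex $u$ grants all its requests if it is not a requester and receives at most $w(u)$ of them. Otherwise it denies them all. A requester $v$ with at least $w(v)$ granted units uses exactly $w(v)$ of them. The used units form a $w$-matching, which we commit.

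If $uv$ is assigned to a good vertex $v$, then $2w(v)/g(v)\le16\pi(v)\le16\pi(u)\le w(u)/2$. So $v$ sends at most $\lceil w(u)/2\rceil$ requests to $u$. Under a uniform label each starting position has probability at most $2/g(v)$, so $v$ would send at most $32\pi(u)/P$ requests to $u$ in expectation.

Now condition on a label that makes $v$ a requester. Each label of any other vertex has at most twice its uniform probability. Thus $u$ is a requester with probability at most $2/P$, and the expected number of requests to $u$ from vertices other than $v$ is at most $64w(u)/P$. A non-requester $u$ denies $v$ only if this number exceeds $w(u)/2$. Each request of $v$ is therefore denied with probability at most $130/P\le1/4$. By Markov's inequality, $v$ is saturated with conditional probability at least $1/2$.

A good vertex is a requester with probability at least $2/(3P)$, so it is saturated with probability at least $1/(3P)$. The number $m'$ of edges after the step therefore satisfies
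\begin{equation}\label{eq:step}
\E[m'-6n]\le(1-2^{-12})(m-6n).
\end{equation}

\medskip\noindent\textbf{A batch of steps.}
Consider $t=\lfloor\kappa\sqrt{\log n}\rfloor$ steps with independent labelings, where $\kappa>0$ is a constant. There are $\Lambda^{O(t)}=n^{O(1)}$ sequences of labelings. Given the sequence, the outcome at a vertex is determined by its neighborhood of some radius $R=O(t)$. Choose $\kappa$ so small that $(R\Delta_0)^R\le n^\gamma$.

To collect these neighborhoods, form for each $i\in[\Delta_0]$ the table that lists the $i$th neighbor of every vertex, or the vertex itself if there is none. Cut each table into $R$ chunks of $O(n/R)$ entries. Give each of the $(R\Delta_0)^R$ sequences of $R$ chunks to a separate machine. From each vertex of the first chunk there is at most one walk of length $R$ whose $j$th move is listed in the $j$th chunk for all $j$. The machine outputs these walks, which take $O(n)$ words. Every walk of length $R$, with pauses allowed, arises in this way. Sorting the walks by their first vertex gives each vertex its neighborhood, in $O(n^\gamma)$ words.

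The number of edges after the batch is half the sum of the final degrees, and each final degree can now be evaluated on one machine. By~\eqref{eq:step} and Lemma~\ref{lem:condexp}, in $O(1)$ rounds we find and execute a sequence that leaves at most $6n+(1-2^{-12})^t(m-6n)$ edges. Initially $m\le n\Lambda$, so $O(1/\kappa)$ batches leave at most $7n$ edges.
\end{proof}

\end{document}
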